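\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\n{\nabla}
\def\cL{\mathcal L}
\def\cC{\mathcal C}
\def\HS{\mathrm{HS}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}

\title[Dimension-free Schauder theory for Brenier maps]{Dimension-free Schauder theory in Caffarelli's log-concave perturbation theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the two-sided hypotheses of Caffarelli's contraction theorem control one more derivative than the theorem states: the Jacobian matrix of the Brenier map is Lipschitz in the Hilbert--Schmidt norm, with a constant independent of the dimension. From this we obtain dimension-free Schauder estimates of every noninteger order for bi-Lipschitz Brenier maps, with the optimal gain of two derivatives. As an application, the map and its Jacobian matrix depend on the two measures in a Lipschitz way, uniformly in space and in the dimension.
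\end{abstract}

\maketitle

\section{Introduction}

Let $\mu=e^{-V}dx$ and $\nu=e^{-W}dx$ be probability measures on $\R^n$. The \emph{Brenier map} from $\mu$ to $\nu$ is the unique gradient $T=\n\varphi$ of a convex function with $T_\sharp\mu=\nu$ \cite{Br}. When $\varphi$ is smooth, it solves the Monge--Amp\`ere equation
\begin{equation}\label{MA}
\log\det D^2\varphi=W(\n\varphi)-V .
\end{equation}
Applying Caffarelli's contraction theorem \cite{Caf00} (see also \cite{CP}) to $T$ and to $T^{-1}$ gives the following statement.

\begin{theorem}[Caffarelli]\label{thm:caf}
Suppose that, for some $0<\alpha\le\beta$,
\begin{equation}\label{two}
\alpha\Id\le D^2V\le\beta\Id,\qquad \alpha\Id\le D^2W\le\beta\Id .
\end{equation}
Then, with $\Lambda=\sqrt{\beta/\alpha}$,
\begin{equation}\label{ell}
\Lambda^{-1}\Id\le D^2\varphi\le\Lambda\Id .
\end{equation}
\end{theorem}

The theorem is useful because $n$ does not appear in it. De Philippis and Figalli \cite{DPF} described what happens when the contraction bound is attained or nearly attained, and their application to the Poincar\'e inequality was sharpened in \cite{CF}. Other works extend the bound to wider classes of measures \cite{CFJ,DPS,AF,Gw}. These results concern the size of $\n T$. Its continuity, and the higher regularity of $T$, come from a different theory \cite{Caf90,CEF}. There the constants depend on $n$, and also on the point, since $V$ and $W$ grow quadratically. This leaves two questions.
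\begin{itemize}
\item[-] \emph{Regularity}: Does the whole Schauder theory for \eqref{MA} hold with constants independent of $n$?
\item[-] \emph{Stability}: Does a small change of $V$ and $W$ produce a small change of $\n T$, at every point and independently of $n$?
\end{itemize}

We answer both in the affirmative. Below, $|\cdot|$ is the operator norm of a matrix or of a multilinear form, $\|\cdot\|_\HS$ is the Hilbert--Schmidt norm, and $\varphi_e=\partial_e\varphi$. The first result needs nothing beyond \eqref{two}. In particular $D^2V$ and $D^2W$ may be discontinuous.

\begin{theorem}[Lipschitz Jacobian]\label{thm:lip}
Under \eqref{two}, the Brenier map is of class $C^{1,1}$ and
\[
\|\n T(x)-\n T(y)\|_\HS\le C\,\frac{\beta^{3/2}}{\alpha}\,|x-y|\qquad\text{for all }x,y\in\R^n,
\]
where $C$ is a numerical constant.
\end{theorem}

This is a consequence of an affine invariant estimate in which the convexity of $V$ and $W$ plays no role. Call a triple $(\varphi,V,W)$ of smooth functions on $\R^n$ \emph{admissible} if it solves \eqref{MA}, if \eqref{ell} holds for some $\Lambda$, and if the second and third derivatives of $V$ and $W$ are bounded. These conditions are qualitative: the bounds they involve enter our estimates only when displayed.

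\begin{theorem}[Third derivatives]\label{thm:calabi}
Let $(\varphi,V,W)$ be admissible, set $M:=D^2\varphi$, and suppose that
\begin{equation}\label{kappa}
-\kappa M\le D^2V\le\kappa M,\qquad -\kappa M^{-1}\le D^2W(\n\varphi)\le\kappa M^{-1}\qquad\text{on }\R^n.
\end{equation}
Then, for a numerical constant $C$ and every $e\in\R^n$,
\[
\tr\big[(M^{-1}D^2\varphi_e)^2\big]\le C\kappa\,\varphi_{ee}\qquad\text{on }\R^n .
\]
\end{theorem}

To state the Schauder estimates we need H\"older classes that allow quadratic growth. For $0<s<2$ we write $V\in\cC^s(\beta)$ if for each $x$ there is an affine function $\ell_x$ such that
\[
|V(y)-\ell_x(y)|\le\beta\big(|x-y|^s+|x-y|^2\big)\qquad\text{for all }y.
\]
For example, the sum of a function with bounded Hessian and of a $C^s$ function belongs to such a class. For $s=m+\theta$, with $m\ge2$ an integer and $\theta\in(0,1)$, we write $V\in\cC^s(\beta)$ if $|D^jV|\le\beta$ for $2\le j\le m$ and $|D^mV(x)-D^mV(y)|\le\beta|x-y|^\theta$ for $|x-y|\le1$. Only operator norms appear in these conditions.

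\begin{theorem}[Schauder estimates]\label{thm:schauder}
Let $s=m+\theta$, with $m\ge0$ an integer and $\theta\in(0,1)$. Let $(\varphi,V,W)$ be admissible, and assume \eqref{ell} and $V,W\in\cC^s(\beta)$. Given unit vectors $e_1,\dots,e_m$, set $U:=D^2\partial_{e_1}\cdots\partial_{e_m}\varphi$. Then
\[
\|U(x)-U(y)\|_\HS\le C|x-y|^\theta\qquad\text{whenever }|x-y|\le1,
\]
and also $\|U\|_\HS\le C$ if $m\ge1$. The constant $C$ depends only on $s$, $\beta$ and $\Lambda$.
\end{theorem}

Thus any dimension-free bound of the form \eqref{ell} can be upgraded to full regularity. Admissibility is removed by mollifying the potentials, provided that \eqref{ell} survives this operation. This is the case under \eqref{two}. Hence Caffarelli's map is $C^{2,\theta}$ for every $\theta<1$, and it is $C^{s+1}$ when $V,W\in\cC^s(\beta)$ with $s>2$, always with dimension-free bounds. It is also the case for the map from the standard Gaussian measure $\gamma_n$ to $e^{-h}\gamma_n$, with $h$ an $L$-Lipschitz function, for which Gw\'o\'zd\'z \cite{Gw} proved \eqref{ell} with $\Lambda=\Lambda(L)$. For that map $\n T$ is therefore $\theta$-H\"older in the Hilbert--Schmidt norm for every $\theta<1$, with a constant depending only on $L$ and $\theta$.

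\begin{remark}
The results are optimal in three respects.

(i) The Hilbert--Schmidt norm cannot be replaced by a Schatten norm of exponent $p<2$. For the $n$-fold product of a non-affine map of the line, and $e=n^{-1/2}(1,\dots,1)$, the supremum of that norm of $\partial_e\n T$ is of order $n^{1/p-1/2}$.

(ii) One cannot gain more than two derivatives. For $n=1$ and $\nu=\gamma_1$, equation \eqref{MA} reads $V=(\varphi')^2/2-\log\varphi''+\mathrm{const}$.

(iii) The upper bound on $D^2W$ in Theorem \ref{thm:lip} cannot be dropped. Let $T_R$ be the monotone map from $\gamma_1$ to $\gamma_1$ conditioned on $(-\infty,R]$. Then $T_R'(R+t/R)\to(1+e^t)^{-1}$ as $R\to\infty$, so the functions $T_R'$ have no common modulus of continuity.
\end{remark}

Our last theorem answers the second question.

\begin{theorem}[Stability]\label{thm:stab}
For $i=0,1$, let $T_i$ be the Brenier map from $e^{-V_i}dx$ to $e^{-W_i}dx$, where $V_i,W_i$ satisfy \eqref{two}. Then
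\[
\sup|T_1-T_0|+\sup\|\n T_1-\n T_0\|_\HS\le C(\alpha,\beta)\big(\sup|\n V_1-\n V_0|+\sup|\n W_1-\n W_0|\big).
\]
\end{theorem}

This gives a pointwise counterpart, in the opposite direction, to the stability theorem of \cite{DPF}. Take $\gamma_n$ as the source and $\alpha=1$. Suppose that $e^{-W_0}dx$ has a $k$-dimensional standard Gaussian factor and that $|\n W_1-\n W_0|\le\delta$. Then, by the Hoffman--Wielandt inequality, the $k$ largest eigenvalues $\lambda_i$ of $\n T_1$ satisfy $\sum_i(1-\lambda_i)^2\le C(\beta)\delta^2$ at every point.

The closest earlier result is due to Klartag and Kolesnikov \cite{KK}. Adapting the computation of Calabi \cite{Cal}, they bounded $\|D^2\varphi_e\|_\HS$ independently of $n$, assuming \eqref{two} together with bounds of the same type on the third derivatives of $V$ and $W$. That estimate gains no derivative. Integrated third order bounds are in \cite{Kol13}. For the non-optimal maps built from the heat flow, higher regularity is studied in \cite{CE,St}. Dimension-free Schauder estimates for linear equations go back to \cite{CD}, where the coefficients are trace class perturbations of constant ones. The linearization of \eqref{MA} is not of this type, even for product measures.

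Our proof regards $D^2\varphi$ as a map from $\R^n$, with the Hessian metric of \cite{Cal,Kol14}, to the space of positive definite matrices. The tension field of this map is bounded by $2\kappa$ in operator norm. (A similar point of view on Calabi's theorem is taken in \cite{JX}.) Calabi's computation differentiates the tension field, and this is where third derivatives of $V$ and $W$ would enter. We apply the computation instead to a nearby matrix field, which is not a Hessian but has a Lipschitz tension field. We construct this field in a norm which is strong enough to preserve Calabi's inequality, and in which the linear estimates do not depend on $n$. Theorem \ref{thm:schauder} then follows from semigroup interpolation, as in \cite{DL}, and from an iteration over scales in the spirit of \cite{Caf89}.

\section{Proof of Theorems \ref{thm:lip} and \ref{thm:calabi}}

In this section $C$ denotes numerical constants. Let $(\varphi,V,W)$ and $\kappa$ be as in Theorem \ref{thm:calabi}. The linearization of \eqref{MA} is
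\[
\cL f:=\tr(M^{-1}D^2f)-\n W(\n\varphi)\cdot\n f ,
\]
and we let it act entrywise on vectors and matrices. Differentiating \eqref{MA} once and twice we get
\begin{equation}\label{diff}
\cL\varphi_e=-V_e,\qquad \cL M=S+B,
\end{equation}
where the symmetric matrices $S$ and $B$ are defined by
\[
Se\cdot e:=\tr\big[(M^{-1}D^2\varphi_e)^2\big],\qquad B:=M\,D^2W(\n\varphi)\,M-D^2V .
\]
By \eqref{MA} we also have $\cL f=e^V\operatorname{div}(e^{-V}M^{-1}\n f)$. So $\cL$ is the weighted Laplacian of the complete metric $g:=M$ with the measure $e^{-V}dx$. The function $\varphi_e$ has $g$-gradient $e$ and $g$-Hessian $\frac12D^2\varphi_e$. Bochner's formula for $\varphi_e$ and \eqref{diff} therefore give Kolesnikov's expression \cite{Kol14} for the Bakry--\'Emery tensor:
\begin{equation}\label{ric}
\Ric=\tfrac14S+\tfrac12\big(D^2V+M\,D^2W(\n\varphi)\,M\big)\ge\tfrac14S-\kappa M .
\end{equation}

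Subscripts $j,k,l$ will refer to a $g$-orthonormal frame. Thus $Y_k$ is the entrywise derivative of a matrix field $Y$ along the $k$-th vector of the frame. We say that linear coordinates are \emph{normalized at $x$} if $M(x)=\Id$, and we then use the standard basis as the frame at $x$. For a symmetric matrix field $Y$ we define, in coordinates normalized at $x$,
\[
|Y|_g(x):=|Y(x)|,\qquad |\n Y|_g(x):=\Big|\sum_kY_k(x)^2\Big|^{1/2}.
\]
These quantities do not depend on the choices made. In the same coordinates, the Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
\Big|\sum_kY_k\,U\,Y'_k\Big|\le|\n Y|_g\,|U|\,|\n Y'|_g\qquad\text{for every matrix }U.
\end{equation}
For a positive definite field $N$ set $Q(N):=\sum_kN_kN^{-1}N_k$. Since $D^3\varphi$ is a symmetric tensor, $Q(M)=S$. Note also that $|B|_g\le2\kappa$. Our goal is to prove that
\[
\sigma:=\sup|S|_g=\sup|\n M|_g^2\le C\kappa .
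\]

We begin with a matrix version of the Bochner formula of Eells and Sampson \cite{ES}. For $N=M$ it reduces to the inequality of Calabi type used in \cite{KK}. Let $N$ be a smooth field of positive definite matrices. Equip the trivial bundle $\R^n\times\R^n$ with the scalar product $\langle u,v\rangle:=Nu\cdot v$, and set
\[
Z_k:=N^{-1}N_k,\qquad \Pi:=\sum_kZ_k^2=N^{-1}Q(N),\qquad h:=N^{-1}\big(\cL N-Q(N)\big).
\]
These endomorphisms are self-adjoint for $\langle\cdot,\cdot\rangle$. The connection $\mathsf D_k:=\partial_k+\frac12Z_k$ is compatible with $\langle\cdot,\cdot\rangle$, and it acts on endomorphisms by $\mathsf D_kh=\partial_kh+\frac12[Z_k,h]$. Let $\lambda_N$ be the largest eigenvalue of $\Pi$.

\begin{lemma}\label{lem:bochner}
Fix a point $x$ and a unit eigenvector $e$ of $\Pi(x)$ with eigenvalue $\lambda_N(x)$. Set
\[
q:=\sum_k\langle\Pi Z_ke,Z_ke\rangle,\qquad q':=\sum_{k,l}S_{kl}\langle Z_ke,Z_le\rangle,\qquad H^2:=\sum_k\langle(\mathsf D_kh)e,(\mathsf D_kh)e\rangle .
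\]
There is a smooth function $\zeta\le\lambda_N$ near $x$, with $\zeta(x)=\lambda_N(x)$, such that at $x$
\begin{equation}\label{calabi}
\cL\zeta\ge\tfrac12\lambda_N^2-2\kappa\lambda_N-2\lambda_N^{1/2}H-\tfrac12(q-q').
\end{equation}
If $N=M$, then $q=q'$.
\end{lemma}

\begin{proof}
Regard $Z=N^{-1}dN$ as a one-form with values in endomorphisms, and couple $\mathsf D$ with the Levi-Civita connection of $g$. We have $(dZ)_{jk}=-[Z_j,Z_k]$. It follows that $\mathsf D_jZ_k=\mathsf D_kZ_j$, and that the curvature of $\mathsf D$ is $F_{jk}=-\frac14[Z_j,Z_k]$. The weighted divergence of $Z$ is $N^{-1}\cL N-\sum_kZ_k^2=h$. Let $\boldsymbol\Delta$ be the weighted connection Laplacian. Writing $\mathsf D_j\mathsf D_jZ_k=\mathsf D_j\mathsf D_kZ_j$ and commuting the two derivatives, we obtain
\[
\boldsymbol\Delta Z_k=\mathsf D_kh+\sum_l\Ric_{kl}Z_l+\frac14\sum_j\big[Z_j,[Z_j,Z_k]\big].
\]
Extend $e$ by parallel transport along the geodesics issuing from $x$, and set $\zeta:=\langle\Pi e,e\rangle$. At $x$ we have $\mathsf De=0$ and $\boldsymbol\Delta e=0$. Since $\mathsf D_jZ_k$ is self-adjoint,
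\[
\cL\zeta=2\sum_{j,k}\langle(\mathsf D_jZ_k)^2e,e\rangle+2\sum_k\langle Z_ke,(\boldsymbol\Delta Z_k)e\rangle\ge2\sum_k\langle Z_ke,(\boldsymbol\Delta Z_k)e\rangle .
\]
The matrix $\langle Z_ke,Z_le\rangle$ is nonnegative and has trace $\lambda_N$. Hence the term $\mathsf D_kh$ contributes at least $-2\lambda_N^{1/2}H$, and by \eqref{ric} the Ricci term contributes at least $\frac12q'-2\kappa\lambda_N$. Finally, $q=\sum_{j,k}\langle Z_jZ_ke,Z_jZ_ke\rangle$, so
\[
\sum_{j,k}\big\langle Z_ke,\big[Z_j,[Z_j,Z_k]\big]e\big\rangle=q-2\sum_{j,k}\langle Z_jZ_ke,Z_kZ_je\rangle+\lambda_N^2\ge\lambda_N^2-q .
\]
This proves \eqref{calabi}. If $N=M$, then in normalized coordinates $\Pi=S$, and the vectors $Z_ke$ are the columns of the symmetric matrix $D^2\varphi_e$. Thus $q=q'=\tr(D^2\varphi_e\,S\,D^2\varphi_e)$.
\end{proof}

The next lemma is purely qualitative. We state it under a slightly weaker assumption than admissibility, which will be needed later.

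\begin{lemma}\label{lem:finite}
We have $\sigma<\infty$. This remains true if, in the definition of admissibility, the boundedness of $D^3V$ is replaced by $|D^3V|\le C_0(1+|D^3\varphi|)$ for some $C_0$.
\end{lemma}

\begin{proof}
In this proof the constants $C_i$ may depend on $n$ and on the triple. Take $N=M$, so that $h=M^{-1}B$ and $H\le C_1(1+\lambda_M^{1/2})$. Then \eqref{calabi} gives $\cL\zeta\ge\frac14\lambda_M^2-C_2$. For $R\ge1$ let $w:=A(1-|x|^2/R^2)^{-2}$ on $B_R$. The drift of $\cL$ grows at most linearly, so $\cL w\le C_3w^2/A$, with $C_3$ independent of $R$. If $\lambda_M-w$ had a positive maximum, then at the maximum point
\[
\tfrac14\lambda_M^2-C_2\le\cL\zeta\le\cL w\le C_3\lambda_M^2/A,\qquad\lambda_M>A .
\]
This is impossible when $A$ is large, independently of $R$. Letting $R\to\infty$ we get $\lambda_M\le A$.
\end{proof}

As a consequence, $\cL$ is uniformly elliptic and has smooth, globally Lipschitz coefficients. Let $P_t$ be the semigroup of the corresponding stochastic differential equation. It preserves Lipschitz functions, with constants that a priori depend on $n$, and $P_tf$ is smooth for $t>0$. Moreover $\cL\log(1+|x|^2)$ is bounded, so bounded subsolutions of the heat equation obey the maximum principle.

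\begin{lemma}\label{lem:grad}
Set $\tau:=3\sigma+4\kappa$. For every bounded continuous field $G$ of symmetric matrices,
\[
|P_tG|_g\le e^{\tau t}\sup|G|_g,\qquad|\n P_tG|_g\le t^{-1/2}e^{\tau t}\sup|G|_g .
\]
\end{lemma}

\begin{proof}
By \eqref{diff} we have $\cL M\le\tau M$, hence $P_tM\le e^{\tau t}M$. This gives the first bound.

For the second, let $F_0:\R^n\to\R^n$ be bounded and Lipschitz, and set
\[
F:=P_tF_0,\qquad u:=M^{-1}F\cdot F,\qquad p:=\sum_kM^{-1}F_k\cdot F_k .
\]
In normalized coordinates, $(M^{-1})_j=-M_j$ and $\cL(M^{-1})=2S-\cL M=S-B$. Also $\sum_j|M_jv|^2=Sv\cdot v$ for every vector $v$. Therefore
\[
(\cL-\partial_t)u=2p-4\sum_jM_jF\cdot F_j+(S-B)F\cdot F\ge p-(3\sigma+2\kappa)u .
\]
Denote by $F_{jk}$ the $g$-Hessian of the components of $F$. By Bochner's formula and \eqref{ric},
\begin{align*}
(\cL-\partial_t)p&=2\sum_{j,k}|F_{jk}|^2+2\sum_{k,l}\Ric_{kl}F_k\cdot F_l-4\sum_{j,k}M_jF_k\cdot F_{jk}+\sum_k(S-B)F_k\cdot F_k\\
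&\ge-(\sigma+4\kappa)p .
\end{align*}
Thus $(\partial_t-\cL)(tp+u)\le\tau(tp+u)$, and the maximum principle gives
\[
tp\le e^{\tau t}P_t\big(M^{-1}F_0\cdot F_0\big).
\]
By approximation this holds for every bounded continuous $F_0$. Choose $F_0=Ge$ with $e\in\R^n$ fixed. Then $M^{-1}F_0\cdot F_0\le\varphi_{ee}\sup|G|_g^2$, and $P_t\varphi_{ee}\le e^{\tau t}\varphi_{ee}$. In normalized coordinates $p=\sum_k(P_tG)_k^2\,e\cdot e$, so the second bound follows by taking the supremum over $e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:calabi}]
We may assume that $\sigma>0$ and that $\delta:=\kappa/\sigma\le1/2$. We have to bound $\delta$ from below by a positive numerical constant.

We first construct a matrix field close to $M$ whose tension field is Lipschitz. On bounded $C^1$ fields of symmetric matrices with bounded gradient, consider the complete norm
\[
\|Y\|_*:=\sup|Y|_g+\sigma^{-1/2}\sup|\n Y|_g .
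\]
Let $\omega:=A\sigma$, with $A\ge14$ to be chosen, so that $\omega\ge2\tau$. By Lemma \ref{lem:grad}, the resolvent $\mathcal RG:=\int_0^\infty e^{-\omega t}P_tG\,dt$ satisfies
\[
\|\mathcal RG\|_*\le CA^{-1/2}\sigma^{-1}\sup|G|_g .
\]
By \eqref{CS}, if $\|Y\|_*,\|Y'\|_*\le1/2$ then
\[
|Q(M+Y)-Q(M+Y')|_g\le C\sigma\|Y-Y'\|_* .
\]
Recall that $|B|_g\le2\delta\sigma$. We can therefore fix a numerical constant $A$ such that
\[
Y\mapsto\mathcal R\big(B+Q(M)-Q(M+Y)\big)
\]
is a contraction of the ball $\{\|Y\|_*\le\delta\}$ into itself. Its fixed point $Y$ is smooth, by local elliptic regularity. By \eqref{diff}, the field $N:=M+Y$ solves
\begin{equation}\label{N}
\cL N-Q(N)=\omega Y,\qquad\|Y\|_*\le\delta .
\end{equation}

We now estimate the terms of \eqref{calabi} for this $N$, in coordinates normalized at a given point. Conjugation by $N^{1/2}$ turns $\langle\cdot,\cdot\rangle$ into the Euclidean scalar product, and it turns $Z_k$ into the symmetric matrix
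\[
\hat Z_k=N^{-1/2}N_kN^{-1/2}=M_k+E_k,\qquad\text{where }\Big|\sum_kE_k^2\Big|^{1/2}\le C\delta\sqrt\sigma .
\]
By \eqref{CS}, the matrix $\hat\Pi:=\sum_k\hat Z_k^2$ satisfies $|\hat\Pi-S|\le C\delta\sigma$. In particular
\begin{equation}\label{lam}
|\lambda_N-\lambda_M|\le C\delta\sigma .
\end{equation}
Let $\hat e:=N^{1/2}e$, and let $X$ be the matrix with columns $\hat Z_k\hat e$. The matrix $X_0:=D^2\varphi_{\hat e}$, with columns $M_k\hat e$, is symmetric, and
\[
\|X_0\|_\HS\le\sqrt\sigma,\qquad\|X-X_0\|_\HS\le C\delta\sqrt\sigma .
\]
Both $q=\tr(X^{\mathsf T}\hat\Pi X)$ and $q'=\tr(XSX^{\mathsf T})$ thus differ from $\tr(X_0SX_0)$ by at most $C\delta\sigma^2$. Finally, \eqref{N} says that $h=\omega N^{-1}Y$. Hence
\[
\mathsf D_kh=\omega N^{-1}Y_k-\tfrac12(Z_kh+hZ_k),\qquad H\le C\omega\delta\sqrt\sigma\le C\delta\sigma^{3/2}.
\]
Since $\kappa=\delta\sigma$ and $\lambda_N\le C\sigma$, inequality \eqref{calabi} becomes
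\[
\cL\zeta\ge\tfrac12\lambda_N^2-C\delta\sigma^2 .
\]

Apply this at a maximum point $x_\eta$ of $\lambda_N-\eta\log(1+|x|^2)$. As $\eta\to0$, we have $\lambda_N(x_\eta)\to\sup\lambda_N$ and $\limsup\cL\zeta(x_\eta)\le0$. Therefore $\sup\lambda_N\le C\sqrt\delta\,\sigma$. By \eqref{lam} we conclude that $\sigma\le C\sqrt\delta\,\sigma$, which is the required lower bound on $\delta$.
\end{proof}

If \eqref{ell} holds and $|D^2V|,|D^2W|\le\beta$, then \eqref{kappa} holds with $\kappa=\beta\Lambda$. Theorem \ref{thm:calabi} then gives, for every unit vector $e$,
\begin{equation}\label{flat}
\|D^2\varphi_e\|_\HS^2\le\Lambda^2\,Se\cdot e\le C\beta\Lambda^4 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:lip}]
Convolve $V$ and $W$ with a smooth, compactly supported probability density, and renormalize. This preserves \eqref{two} and makes the third derivatives bounded. The new Brenier potential satisfies \eqref{ell} by Theorem \ref{thm:caf}, and it is smooth by \cite{Caf90,CEF}. So \eqref{flat} applies, with $\beta\Lambda^4=\beta^3/\alpha^2$. As the kernel shrinks, the maps converge locally uniformly to $T$, by the Arzel\`a--Ascoli theorem and the uniqueness of the Brenier map. The estimate passes to the limit.
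\end{proof}

\section{Proof of Theorem \ref{thm:schauder}}

From now on we use Euclidean derivatives. Functions with values in vectors, matrices or tensors are measured in the Hilbert--Schmidt norm, and we set
\[
[F]_\theta:=\sup_{0<|x-y|\le1}\frac{\|F(x)-F(y)\|_\HS}{|x-y|^\theta},\qquad\|F\|_\theta:=\|F\|_\infty+[F]_\theta .
\]
In Lemmas \ref{lem:semi}--\ref{lem:rem} we assume that $(\varphi,V,W)$ is admissible, that \eqref{ell} holds, and that $|D^2V|,|D^2W|\le\beta$. The constants there depend only on $\Lambda$, $\beta$ and $\theta\in(0,1)$.

\begin{lemma}\label{lem:semi}
For $0<t\le1$ and every continuous $F:\R^n\to\R^d$, with $d$ arbitrary,
\begin{gather}
\|\n P_tF\|_\infty\le C\|\n F\|_\infty,\qquad\|\n P_tF\|_\infty\le Ct^{-1/2}\|F\|_\infty,\label{s1}\\
\|D^2P_tF\|_\infty+t^{\theta/2}[D^2P_tF]_\theta\le Ct^{-1/2}\|\n F\|_\infty .\label{s2}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{ric} we have $\Ric\ge-\beta\Lambda g$. For scalar $f$, the Bakry--\'Emery estimates \cite[Sections 3.2 and 4.7]{BGL} and \eqref{ell} give
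\[
|\n P_tf|^2\le CP_t|\n f|^2,\qquad t|\n P_tf|^2\le CP_t(f^2).
\]
Summing over the components of $F$ we obtain \eqref{s1}.

To prove \eqref{s2} we may assume that $F$ is smooth and Lipschitz. Let $a:=M^{-1}$ and $b:=-\n W(\n\varphi)$. The gradient $\xi:=\n P_tF$ solves
\[
\partial_t\xi=\cL\xi+\mathcal B\xi,\qquad(\mathcal B\xi)_j:=\sum_{k,l}\partial_ja^{kl}\,\partial_k\xi_l+\sum_k\partial_jb^k\,\xi_k .
\]
By \eqref{flat}, the map $e\mapsto\partial_ea$ is bounded from $\R^n$ to the Hilbert--Schmidt matrices. Its adjoint has the same norm, so pointwise
\[
\|\mathcal B\xi\|_\HS\le C\big(\|\xi\|_\HS+\|\n\xi\|_\HS\big).
\]
In particular, any solution of the system satisfies $(\partial_t-\cL)\|\xi\|_\HS^2\le C\|\xi\|_\HS^2$, so bounded solutions are unique. By \eqref{s1}, the equation
\begin{equation}\label{duh}
\xi_t=P_t(\n F)+\int_0^tP_{t-r}(\mathcal B\xi_r)\,dr
\end{equation}
can be solved by contraction in the norm $\sup_{t\le t_0}\big(\|\xi_t\|_\infty+\sqrt t\,\|\n\xi_t\|_\infty\big)$, with $t_0=t_0(\Lambda,\beta)$. By uniqueness its solution is $\n P_tF$. This bounds the first term in \eqref{s2} for $t\le t_0$. For larger $t$ we use $P_t=P_{t_0}P_{t-t_0}$ and \eqref{s1}.

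Writing $P_t=P_{t/2}P_{t/2}$, we deduce that $\|D^2P_tG\|_\infty\le Ct^{-1}\|G\|_\infty$ for every bounded vector valued $G$. Together with \eqref{s1}, this gives $[\n P_tG]_\theta\le Ct^{-(1+\theta)/2}\|G\|_\infty$. Inserting this bound in \eqref{duh}, where $\|\mathcal B\xi_r\|_\infty\le Cr^{-1/2}\|\n F\|_\infty$, we control the second term in \eqref{s2}.
\end{proof}

\begin{lemma}\label{lem:lin}
Let $f:\R^n\to\R$ satisfy $[f]_\theta<\infty$. Then $\|\n P_tf\|_\infty\le Ct^{(\theta-1)/2}[f]_\theta$ for $t\le1$. Moreover, if $u\in C^2$ is Lipschitz and $\cL u=f$, then
\[
\|D^2u\|_\theta\le C\big(\|\n u\|_\infty+[f]_\theta\big).
\]
\end{lemma}

\begin{proof}
By homogeneity we may assume that $[f]_\theta\le1$. For $r\le1$ we have $|f(x)-f(y)|\le r^\theta+2r^{\theta-1}|x-y|$ for all $x,y$. So the function
\[
f_r(x):=\inf_y\big\{f(y)+2r^{\theta-1}|x-y|\big\}
\]
is $2r^{\theta-1}$-Lipschitz, and $0\le f-f_r\le r^\theta$. Take $r=\sqrt t$ and $\theta':=(1+\theta)/2$, and apply Lemma \ref{lem:semi} separately to $f_r$ and $f-f_r$. We get the first claim, as well as
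\[
\|D^2P_tf\|_\infty\le Ct^{\theta/2-1},\qquad[D^2P_tf]_{\theta'}\le Ct^{(\theta-\theta')/2-1}.
\]
By It\^o's formula, $u=P_1u-\int_0^1P_tf\,dt$. The term $P_1u$ is controlled by \eqref{s2}. The Hessian of the integral is bounded. Its increment between two points at distance $\rho\le1$ is at most
\[
C\int_0^{\rho^2}t^{\theta/2-1}dt+C\rho^{\theta'}\int_{\rho^2}^1t^{(\theta-\theta')/2-1}dt\le C\rho^\theta .\qedhere
\]
\end{proof}

Since $\cL\varphi_e=-V_e$, and both $\varphi_e$ and $V_e$ are Lipschitz, we obtain at once
\begin{equation}\label{base}
\|D^2\varphi_e\|_\theta\le C\qquad\text{for every unit vector }e .
\end{equation}

To treat potentials with fewer than two derivatives, we shall perturb solutions of \eqref{MA}. Set $\tn w:=\|\n w\|_\infty+\|D^2w\|_\theta$. If $\tn w\le1/(2\Lambda)$, then $\varphi+w$ solves \eqref{MA} with potentials $\hat V,\hat W$ if and only if
\begin{equation}\label{pert}
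\cL w=f(w):=V-\hat V+(\hat W-W)(\n\varphi+\n w)+R(w).
\end{equation}
Here $R=R_1+R_2$, with
\begin{align*}
R_1(w)&:=W(\n\varphi+\n w)-W(\n\varphi)-\n W(\n\varphi)\cdot\n w,\\
R_2(w)&:=\int_0^1(1-t)\tr\Big[\big((M+tD^2w)^{-1}D^2w\big)^2\Big]dt .
\end{align*}

\begin{lemma}\label{lem:rem}
If $\tn w\le1/(2\Lambda)$, then $\|R(w)\|_\infty\le C\tn w^2$ and $[R(w)]_\theta\le C\tn w^{2-\theta}$.
\end{lemma}

\begin{proof}
We have $|R_1|\le C\tn w^2$ and $|\n R_1|\le C\tn w$, and we interpolate between these bounds. By \eqref{flat} the field $M$ is Lipschitz, so $\|R_2\|_\theta\le C\|D^2w\|_\theta^2$.
\end{proof}

The next lemma replaces the potentials of a solution with nearby ones, up to a correction of $\hat V$ by the perturbation itself.

\begin{lemma}\label{lem:step}
There are $\delta_0,C>0$, depending only on $\Lambda$ and $\theta$, with the following property. Let $(\varphi,V,W)$ be admissible and satisfy \eqref{ell}, and let $\hat V,\hat W$ be smooth with bounded third derivatives. Suppose that, for some $0<a\le\delta\le\delta_0$,
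\[
|\hat V-V|,\,|\hat W-W|\le a,\qquad|D^2V|,\,|D^2W|,\,|D^2\hat V|,\,|D^2\hat W|\le\delta .
\]
Then there is $w$ such that $(\varphi+w,\hat V-w,\hat W)$ is admissible and, for every unit vector $e$,
\[
|w|\le3a,\qquad\tn w\le C\sqrt{a\delta},\qquad\|D^2w_e\|_\theta\le C\delta .
\]
\end{lemma}

\begin{proof}
We use the previous lemmas with $\beta=1$. We have to solve $\cL w-w=f(w)$, with $f(w)$ as in \eqref{pert}. Given $f$ with $\|f\|_\theta<\infty$, the function $\mathcal Kf:=-\int_0^\infty e^{-t}P_tf\,dt$ solves $(\cL-1)\mathcal Kf=f$. It satisfies $\|\mathcal Kf\|_\infty\le\|f\|_\infty$ and, by \eqref{s1} and Lemma \ref{lem:lin}, $\tn{\mathcal Kf}\le C\|f\|_\theta$.

Interpolation along lines shows that $\hat V-V$ and $\hat W-W$ are $C\sqrt{a\delta}$-Lipschitz. By Lemma \ref{lem:rem},
\[
\|f(w)\|_\infty\le2a+C\tn w^2,\qquad\|f(w)\|_\theta\le C\sqrt{a\delta}+C\tn w^{2-\theta}.
\]
Thus, for a suitable $C_1$ and for $\delta_0$ small, the map $w\mapsto\mathcal Kf(w)$ preserves the convex set
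\[
\big\{w:\ |w|\le3a,\ \tn w\le C_1\sqrt{a\delta}\big\}.
\]
This set is compact in $C^2_{\rm loc}$, and the map is continuous on it by dominated convergence. The Schauder--Tychonoff theorem gives a fixed point $w$, which is smooth by local elliptic regularity.

Set $\tilde\varphi:=\varphi+w$ and $\tilde V:=\hat V-w$. Then $D^3\tilde V=D^3\hat V+D^3\varphi-D^3\tilde\varphi$, and $D^3\varphi$ is bounded. By Lemma \ref{lem:finite}, $D^3\tilde\varphi$ is bounded as well, so the new triple is admissible. For small $\delta_0$ it satisfies \eqref{ell} with $2\Lambda$, and the Hessians of its potentials are bounded by $1$. Hence $\|D^2\tilde\varphi_e\|_\theta\le C$ by \eqref{base}.

Finally, subtract the first identity in \eqref{diff} for the two triples. With $\tilde M:=D^2\tilde\varphi$,
\[
\cL w_e=(V-\tilde V)_e+\tr\big[\tilde M^{-1}\,D^2w\,M^{-1}D^2\tilde\varphi_e\big]+\big(\n\hat W(\n\tilde\varphi)-\n W(\n\varphi)\big)\cdot\n\tilde\varphi_e .
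\]
The function $(V-\tilde V)_e$ is $C\delta$-Lipschitz. The trace has $\|\cdot\|_\theta$ norm at most $C\tn w\le C\delta$. The vector $\n\hat W(\n\tilde\varphi)-\n W(\n\varphi)$ is bounded by $C\delta$ and is $C\delta$-Lipschitz, while $\n\tilde\varphi_e$ is bounded and Lipschitz. So $[\cL w_e]_\theta\le C\delta$, and Lemma \ref{lem:lin} gives the last estimate.
\end{proof}

We also need a dimension-free way to regularize the potentials. It is a form of Ilmanen's insertion lemma (see \cite{Be}).

\begin{lemma}\label{lem:ins}
Let $0<s<2$, $V\in\cC^s(\beta)$ and $0<r\le1$. There is a smooth function $V^r$, with bounded third derivatives, such that $|V^r-V|\le4\beta r^s$ and $|D^2V^r|\le4\beta r^{s-2}$.
\end{lemma}

\begin{proof}
Let $c:=2\beta r^{s-2}$, so that $|V(y)-\ell_x(y)|\le\beta r^s+c|x-y|^2$. The functions
\[
V^-(y):=\sup_x\big\{\ell_x(y)-\beta r^s-c|x-y|^2\big\},\qquad V^+(y):=\inf_x\big\{\ell_x(y)+\beta r^s+c|x-y|^2\big\}
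\]
satisfy $V-\beta r^s\le V^-\le V^+\le V+\beta r^s$. The function $V^-+c|y|^2$ is convex, and $V^++c|y|^2$ has Hessian at most $4c\Id$. The convex envelope of the latter lies between the two. It also has Hessian at most $4c\Id$, because it is an infimum of convex combinations of translates of $V^++c|y|^2$. Subtract $c|y|^2$ from this envelope, and convolve with a smooth even probability density supported in $B_r$. The convolution changes the function by at most $cr^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:schauder}]
Assume first that $m\ge2$. We argue by induction on $m$. By \eqref{base} and the inductive hypothesis, $\|D^2\partial_I\varphi\|_\theta\le C$ whenever $\partial_I$ is a derivative along $1\le|I|\le m-1$ unit vectors. In particular each $\n\partial_I\varphi$ is bounded and Lipschitz, and $u:=\partial_{e_1}\cdots\partial_{e_m}\varphi$ is Lipschitz.

Differentiate \eqref{MA} along $e_1,\dots,e_m$. We find that $\cL u+\partial_{e_1}\cdots\partial_{e_m}V$ is a sum, whose number of terms depends only on $m$, of expressions of the two forms
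\[
D^\ell W(\n\varphi)\big[\n\partial_{I_1}\varphi,\dots,\n\partial_{I_\ell}\varphi\big],\qquad\pm\tr\big(M^{-1}D^2\partial_{I_1}\varphi\cdots M^{-1}D^2\partial_{I_\ell}\varphi\big).
\]
Here $I_1,\dots,I_\ell$ is a partition of $\{1,\dots,m\}$ into $\ell\ge2$ blocks. Each trace contains at least two factors bounded in the Hilbert--Schmidt norm, and $M^{-1}$ is bounded and Lipschitz in the operator norm. Hence $[\cL u]_\theta\le C$, and Lemma \ref{lem:lin} gives $\|D^2u\|_\theta\le C$.

Assume now that $s<2$. Equation \eqref{MA} and condition \eqref{ell} are invariant under the rescaling
\[
\big(\varphi,V,W\big)\mapsto\big(r^{-2}\varphi(r\,\cdot),\,V(r\,\cdot),\,W(r\,\cdot)\big).
\]
We shall apply Lemma \ref{lem:step} at increasing scales, with $2\Lambda$ in place of $\Lambda$ and with a fixed exponent $\theta'\in(\theta,1)$ in place of $\theta$. Let $\delta_0$ and $C_*$ be the corresponding constants, and set
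\[
K:=6^{1/s},\qquad r_j:=K^jr_0,\qquad a_j:=16\beta r_j^s,\qquad\delta_j:=La_j ,
\]
where $L\ge1$ is chosen so that $K^2(1+C_*\sqrt L)\le L$. Choose $r_*\le1$, depending only on $s,\beta,\Lambda$, such that for any $r_0$
\[
\delta_j\le\delta_0\ \text{ whenever }r_j\le r_*,\qquad\sum_{j:\,r_j\le r_*}C_*\sqrt L\,a_j\le\frac1{2\Lambda}.
\]
Finally take $r_0\le r_*$ so small that $r_0^2|D^2V|,\,r_0^2|D^2W|\le La_0$. This is possible because $s<2$ and the Hessians are bounded. No constant below depends on $r_0$. Let $J$ be the last index with $r_J\le r_*$.

Start from $(\varphi_{-1},V_{-1},W_{-1}):=(\varphi,V,W)$. For $j=0,\dots,J$, apply Lemma \ref{lem:step} at scale $r_j$ to $(\varphi_{j-1},V_{j-1},W_{j-1})$, with parameters $a_j,\delta_j$ and with the functions $V^{r_j},W^{r_j}$ of Lemma \ref{lem:ins} as $\hat V,\hat W$. Scaling back, we obtain admissible triples
\[
\varphi_j=\varphi_{j-1}+w_j,\qquad V_j=V^{r_j}-r_j^{-2}w_j,\qquad W_j=W^{r_j},
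\]
where
\begin{equation}\label{wj}
\begin{gathered}
r_j^{-2}|w_j|\le3a_j,\qquad\|D^2w_j\|_\infty\le C_*\sqrt L\,a_j,\\
r_j\|D^2\partial_ew_j\|_\infty+r_j^{1+\theta'}[D^2\partial_ew_j]_{\theta'}\le Cr_j^s .
\end{gathered}
\end{equation}
Let us check that the lemma applies at each step. For $j=0$ this follows from Lemma \ref{lem:ins} and the choice of $r_0$. After step $j$, the choice of $r_*$ ensures that $\varphi_j$ satisfies \eqref{ell} with $2\Lambda$. Since $a_{j+1}=6a_j$, we also have
\begin{gather*}
|V^{r_{j+1}}-V_j|\le\tfrac14a_{j+1}+\tfrac14a_j+3a_j\le a_{j+1},\\
r_{j+1}^2|D^2V_j|\le K^2\big(1+C_*\sqrt L\big)a_j\le\delta_{j+1}.
\end{gather*}
The conditions on $W_j$, and on the Hessians of $V^{r_{j+1}}$ and $W^{r_{j+1}}$, follow directly from Lemma \ref{lem:ins}.

Since $r_J>r_*/K$, the Hessians of $V_J$ and $W_J$ are bounded by a constant $C(s,\beta,\Lambda)$. So \eqref{base} gives $\|D^2\partial_e\varphi_J\|_{\theta'}\le C$. Now write $\varphi=\varphi_J-\sum_{j=0}^Jw_j$, and let $\rho:=|x-y|\le1$. If $m=0$, then by \eqref{wj}
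\[
\|D^2\varphi(x)-D^2\varphi(y)\|_\HS\le C\rho+C\sum_j\min\big\{r_j^\theta,\ \rho\,r_j^{\theta-1}\big\}\le C\rho^\theta .
\]
If $m=1$, then $\|D^2\varphi_e\|_\infty\le C+C\sum_jr_j^\theta\le C$, and
\[
\|D^2\varphi_e(x)-D^2\varphi_e(y)\|_\HS\le C\rho^{\theta'}+C\sum_j\min\big\{r_j^\theta,\ \rho^{\theta'}r_j^{\theta-\theta'}\big\}\le C\rho^\theta .\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:stab}}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
Here the constants depend only on $\alpha$ and $\beta$, and we take $\theta=1/2$. Set
\[
\delta:=\sup|\n V_1-\n V_0|+\sup|\n W_1-\n W_0|,
\]
and assume that $\delta<\infty$. Mollify the four potentials with the same kernel. This does not increase $\delta$, and by Theorem \ref{thm:lip} the maps converge in $C^1_{\rm loc}$ as the kernel shrinks. So we may assume that both triples are admissible. Condition \eqref{two} is preserved under convex combinations. Subdividing the segment from $(V_0,W_0)$ to $(V_1,W_1)$, we may therefore assume that $\delta$ is smaller than a constant $\delta_1(\alpha,\beta)$ of our choice.

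Let $\cL$ and $P_t$ be associated with $(\varphi_0,V_0,W_0)$, where $T_0=\n\varphi_0$. By \eqref{ric} and \eqref{two} we have $\Ric\ge(\alpha/\Lambda)g$. The Bakry--\'Emery gradient estimate and Lemma \ref{lem:lin} then give
\[
\|\n P_tf\|_\infty\le C\big(1+t^{-1/4}\big)e^{-\alpha t/\Lambda}[f]_{1/2}\qquad\text{for all }t>0 .
\]
Since $e^{-V_0}dx$ is invariant for $P_t$, it follows that $P_tf\to\int fe^{-V_0}dx$ locally uniformly. Hence
\[
\mathcal K_0f:=-\int_0^\infty\big(P_tf-P_tf(0)\big)\,dt
\]
is well defined and solves $\cL\mathcal K_0f=f-\int fe^{-V_0}dx$. Using Lemma \ref{lem:lin} once more, we get $\tn{\mathcal K_0f}\le C[f]_{1/2}$.

Define $f(w)$ by \eqref{pert}, with $\hat V=V_1$ and $\hat W=W_1$. By Lemma \ref{lem:rem},
\[
[f(w)]_{1/2}\le C\delta+C\tn w^{3/2}.
\]
So, for a suitable $C_1$ and for $\delta_1$ small, the map $w\mapsto\mathcal K_0f(w)$ preserves the set $\{w:\ w(0)=0,\ \tn w\le C_1\delta\}$. As in Lemma \ref{lem:step}, it has a fixed point $w$.

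The function $\varphi_0+w$ is uniformly convex, and it solves \eqref{MA} with potentials $V_1,W_1$ up to an additive constant. Its gradient is thus a diffeomorphism of $\R^n$ that sends $e^{-V_1}dx$ to a multiple of $e^{-W_1}dx$. Both are probability measures, so the multiple is $1$. By the uniqueness of the Brenier map, $T_1=T_0+\n w$, and the bound $\tn w\le C_1\delta$ proves the theorem.
\end{proof}

\end{document}
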